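\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stable solutions of convex gradient systems]{Boundedness of stable solutions of convex gradient systems up to dimension $9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions $u:\Omega\subset\R^N\to\R^m$ of the system $-\Delta u=\nabla F(u)$, where $F$ is any convex $C^2$ function, are controlled in $H^1$ and in $C^\alpha$ by their $L^1$ norm when $N\leq 9$. The estimates hold in the interior and, for zero Dirichlet data, up to the boundary. The constants depend neither on $F$ nor on $m$, and the system need not be cooperative. As a consequence, the extremal solutions of the corresponding Gelfand systems are classical for $N\leq 9$.

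We also show that, in contrast with the scalar case, even the universal $H^1$ estimate fails for every $N\geq 10$, and that without convexity there is no universal $L^\infty$ estimate in any dimension $N\geq 2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the semilinear elliptic system
$$
\left\{
\begin{array}{ll}
-\Delta u=\lambda \nabla F(u)\ \ \ \ \ & \mbox{ in } \Omega \, ,\\
u=0  & \mbox{ on } \partial\Omega \, .
\end{array}
\right. \eqno{(P_\lambda)}
$$
Here $\Omega\subset\R^N$, $N\geq 2$, is a bounded domain of class $C^3$, $\lambda\geq 0$, the unknown $u$ takes values in $\R^m$, and
\begin{equation}\label{convex}
F:\R^m\to\R \mbox{ is } C^2 \mbox{ and convex.}
\end{equation}
We write $\nabla$ for derivatives in $\R^m$ and $D$ for derivatives in $\R^N$. A solution $u\in C^2(\Omega;\R^m)$ of
\begin{equation}\label{system}
-\Delta u=\nabla F(u)\quad\mbox{ in }\Omega
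\end{equation}
is called \emph{stable} if the second variation of the energy is nonnegative:
$$
Q(\xi):=\int_\Omega \left(|D\xi|^2-\nabla^2F(u)\xi\cdot\xi\right)\geq 0\, ,\qquad \forall \xi\in C_c^\infty(\Omega;\R^m).
$$
Solutions of $(P_\lambda)$ are understood to belong to $C^2(\overline\Omega;\R^m)$. Such a solution is \emph{strictly stable} if the first Dirichlet eigenvalue of $-\Delta-\lambda\nabla^2F(u)$ is positive.

For $m=1$, condition (\ref{convex}) says that $f=F'$ is nondecreasing. If $f$ is also positive and superlinear, $(P_\lambda)$ is the Gelfand problem. It has a branch of stable solutions for $0\leq\lambda<\lambda^\ast$, whose limit $u^\ast$ is the extremal solution. For $f(u)=e^u$, $\Omega=B_1$ and $N\geq 10$ one has $u^\ast=-2\log|x|$ (see \cite{JL}). Brezis \cite{Bre} asked whether $u^\ast$ is always bounded for $N\leq 9$, and Brezis and V\'azquez \cite{BV} asked whether it always has finite energy. Both questions were answered by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}. They bounded stable solutions by their $L^1$ norm, independently of $f$, in $H^1$ for every $N$ and in $C^\alpha$ for $N\leq 9$. Their interior estimates require $f\geq 0$, and their global estimates require in addition that $f$ be nondecreasing and convex. Quantitative proofs were given by Cabr\'e \cite{Cq}. Recently, Huang, Zhou and Zou \cite{HZZ} have obtained the interior H\"older estimate for arbitrary $f$, in terms of $\Vert Du\Vert_{L^2}$, and Le \cite{Le} has obtained a global estimate for nondecreasing $f$ bounded from below. We refer to \cite{Csurvey,Dup} for the earlier work in low dimensions.

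Much less is known for $m\geq 2$. Cowan and Fazly \cite{CF} studied cooperative gradient systems with two equations and, for general nonlinearities, obtained bounded extremal solutions in convex domains when $N\leq 3$. The optimal dimensions have been reached for radial solutions \cite{CF,Fa}, and there are classification results for particular potentials, such as powers \cite{FS} or the Toda system \cite{Wa}. To our knowledge, it has remained open whether the theorem of \cite{CFRS} has a counterpart for systems with general nonlinearities. The scalar proofs rely on the inequality of Sternberg and Zumbrun \cite{SZ} for the level sets of $u$ and, in \cite{CFRS,Cq,Le}, on the maximum principle. Neither tool is available for a non-cooperative system.

We answer this question for all convex potentials. No growth condition is imposed, and the derivatives $\partial_kF$ and $\partial_{kl}F$, $k\neq l$, may have any sign.

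\begin{theorem}\label{main}
Let $2\leq N\leq 9$, $m\geq 1$ and let $F$ satisfy (\ref{convex}). There exists $\alpha=\alpha(N)\in(0,1)$ such that the following holds.
\begin{enumerate}
\item[i)] If $u$ is a stable solution of (\ref{system}) in $B_1$, then
$$\Vert Du\Vert_{L^2(B_{1/2})}+\Vert u\Vert_{C^\alpha(\overline B_{1/2})}\leq C\Vert u\Vert_{L^1(B_1)},$$
where $C$ depends only on $N$.
\item[ii)] If $\Omega$ is a bounded $C^3$ domain and $u\in C^2(\overline\Omega;\R^m)$ is a stable solution of (\ref{system}) with $u=0$ on $\partial\Omega$, then
$$\Vert Du\Vert_{L^2(\Omega)}+\Vert u\Vert_{C^\alpha(\overline\Omega)}\leq C\Vert u\Vert_{L^1(\Omega)},$$
where $C$ depends only on $\Omega$.
\end{enumerate}
\end{theorem}

Note that, for $m=1$, part ii) needs neither the lower bound on $f$ nor the additive constant that appear in \cite{Le}.

To apply this to $(P_\lambda)$ we need a notion of superlinearity. We assume that $\nabla F(0)\neq 0$ and that there is a closed cone $K\subset\R^m$, possibly $K=\{0\}$, such that
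\begin{equation}\label{super}
e\cdot\nabla F\leq 0 \mbox{ in }\R^m \mbox{ for all } e\in K,\qquad \lim_{\dist(z,K)\to\infty}\frac{F(z)}{\dist(z,K)^2}=+\infty .
\end{equation}
The choice $K=\{0\}$ covers every superquadratic $F$. For $m=1$, $f>0$ and $K=(-\infty,0]$, we recover the usual condition $f(s)/s\to+\infty$.

\begin{theorem}\label{extremal}
Let $2\leq N\leq 9$, let $\Omega$ be a bounded $C^3$ domain and let $F$ satisfy (\ref{convex}), (\ref{super}) and $\nabla F(0)\neq 0$.
\begin{enumerate}
\item[i)] For every $\lambda_0>0$, the stable solutions of $(P_\lambda)$ with $\lambda\geq\lambda_0$ form a compact subset of $C^2(\overline\Omega;\R^m)$. There are none for large $\lambda$.
\item[ii)] The maximal continuous branch $\{u_\lambda:\,0\leq\lambda<\lambda^\ast\}$ of strictly stable solutions with $u_0=0$ satisfies $0<\lambda^\ast<\infty$ and is relatively compact in $C^2(\overline\Omega;\R^m)$. Every extremal solution $u^\ast$, that is, every limit point of $u_\lambda$ as $\lambda\uparrow\lambda^\ast$, is a classical solution of $(P_{\lambda^\ast})$, and the first eigenvalue of its linearized operator is zero.
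\end{enumerate}
\end{theorem}

The function $-2\log|x|$ shows that boundedness cannot be expected for $N\geq 10$. For systems something stronger happens: the energy estimate, which in \cite{CFRS} holds in all dimensions, breaks down at the same threshold.

\begin{theorem}\label{ten}
Let $N\geq 10$. For every $R>0$ there exist $m\geq 1$, a convex function $F\in C^\infty(\R^m)$ and a stable solution $u$ of (\ref{system}) in $B_1$ such that $|u|\equiv 1$ and $|Du|\equiv R$.
\end{theorem}

Thus the interior $H^1$ estimate holds with a constant independent of $F$ and $m$ if and only if $N\leq 9$. In Theorem \ref{ten} the number $m$ depends on $R$, and we make no claim for fixed $m$. We will also see, in Proposition \ref{nonconvex}, that convexity cannot be dropped from Theorem \ref{main}.

The proof of Theorem \ref{main} uses stability and convexity together, in the form $0\leq Q(\varphi)\leq\int|D\varphi|^2$. They enter only through the next lemma, in which $F$ no longer appears. For a vector field $Y$ in $\R^N$ we put, summing over repeated indices,
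\begin{equation}\label{defA}
\begin{split}
S_{ij}&=\partial_iY_j+\partial_jY_i,\\
A_{jk}&=S_{ij}\,\partial_iY_k-\tfrac12\,\partial_i\left(Y_iS_{jk}\right)+Y_k\,\partial_j\dv Y,
\end{split}
\end{equation}
and
$$
\A(Y)=\int_\Omega A_{jk}\,\partial_ju\cdot\partial_ku,\qquad
\B(Y,\varphi)=\int_\Omega \big(S_{ij}\,\partial_iu\cdot\partial_j\varphi+(\partial_i\dv Y)\,\partial_iu\cdot\varphi\big).
$$

\begin{lemma}\label{key}
Let $\Omega\subset\R^N$ be a $C^3$ domain, let $F$ satisfy (\ref{convex}), let $u\in C^2(\overline\Omega;\R^m)$ be a stable solution of (\ref{system}) and let $Y\in C^2_c(\R^N;\R^N)$. Suppose either that $Y$ is supported in $\Omega$, or that $u=0$ on $\partial\Omega$ and $Y$ is tangent to $\partial\Omega$. Then
$$
2\B(Y,\varphi)\leq\A(Y)+\int_\Omega|D\varphi|^2
$$
for every $\varphi\in H_0^1(\Omega;\R^m)$ with bounded support.
\end{lemma}

\begin{proof}
In both cases $\xi=Y_j\partial_ju$ vanishes on $\partial\Omega$. Denote by $Q(\cdot,\cdot)$ the bilinear form of $Q$. Differentiating (\ref{system}) gives $Q(\partial_ju,Y_j\varphi)=0$. Subtracting this from $Q(\xi,\varphi)$, we get
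\begin{equation}\label{comm}
Q(\xi,\varphi)=\int_\Omega\partial_iY_j\left(\partial_ju\cdot\partial_i\varphi-\partial_{ij}u\cdot\varphi\right).
\end{equation}
An integration by parts with respect to $x_j$ in the last term yields $Q(\xi,\varphi)=\B(Y,\varphi)$. In particular, with $G_{ij}=\partial_iu\cdot\partial_ju$,
$$
Q(\xi)=\B(Y,\xi)=\int_\Omega\Big(S_{ij}\,\partial_iY_k\,G_{jk}+\tfrac12S_{jk}Y_i\,\partial_iG_{jk}+Y_k(\partial_j\dv Y)G_{jk}\Big).
$$
This equals $\A(Y)$ by the divergence theorem, since $Y$ has no normal component on $\partial\Omega$. Finally, stability and $\nabla^2F\geq 0$ give
$$
0\leq Q(\xi-\varphi)=Q(\xi)-2Q(\xi,\varphi)+Q(\varphi)\leq\A(Y)-2\B(Y,\varphi)+\int_\Omega|D\varphi|^2.\qedhere
$$
\end{proof}

With $\varphi=0$ and $Y=|x|^{(2-N)/2}x$, suitably truncated, this is the inequality of \cite[Lemma 2.1]{CFRS}, which controls the radial derivative only. Stability is also combined with the linearized equation for $x\cdot Du$ in \cite{HZZ,Le}, as one step of scalar rigidity arguments. Here the free function $\varphi$ will give direct control of the whole gradient.

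In Section \ref{energy} we prove the $H^1$ estimates, using rapidly oscillating fields $Y$. Section \ref{small} contains the proofs of Theorems \ref{main} and \ref{extremal}, and Section \ref{large} that of Theorem \ref{ten}. Section \ref{last} is devoted to nonconvex potentials. None of the constants in Sections \ref{energy} and \ref{small} depends on $F$ or $m$, except in the proof of Theorem \ref{extremal}.

\section{Some $H^1$ estimates}\label{energy}

In this section and the next one, $F$ satisfies (\ref{convex}). The class of stable solutions with convex potential is invariant under rigid motions and dilations of $\R^N$. Hence we can work in one of the following two situations.
\begin{enumerate}
\item[(I)] $u$ is a stable solution in a neighborhood of $\overline B_1$. We put $U=B_1$ and $\theta=0$.
\item[(II)] $\Omega$ is a $C^3$ domain, $u\in C^2(\overline\Omega;\R^m)$ is a stable solution vanishing on $\partial\Omega$, and
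$$U:=\Omega\cap B_1=\{x\in B_1:\ x_N>\gamma(x')\},$$
where $\gamma(0)=0$ and $\Vert\gamma\Vert_{C^3(\{|x'|\leq 1\})}\leq\theta\leq 1/8$.
\end{enumerate}
If $\Omega$ is bounded and $\theta>0$ is given, then every ball $B_r(x_0)$ with $x_0\in\partial\Omega$ and $r\leq r_0(\Omega,\theta)$ can be brought to situation (II). We write $E=\int_U|Du|^2$, and we fix a radial function $\zeta\in C_c^\infty(B_{3/4})$ with $\zeta=1$ in $B_{1/2}$.

\begin{lemma}\label{flat}
Assume (I) or (II), and let $Y\in C_c^\infty(B_{3/4};\R^N)$. In case (II) suppose that $Y_N=0$ on $\{x_N=0\}$. Then
\begin{equation}\label{master}
2\B(Y,\varphi)\leq\A(Y)+\int_U|D\varphi|^2+C_Y\theta\left(E+\int_U|D\varphi|^2\right)
\end{equation}
for every $\varphi\in H_0^1(U;\R^m)$, where $C_Y$ depends only on $Y$.
\end{lemma}

\begin{proof}
Case (I) is contained in Lemma \ref{key}. In case (II), let
$$\widetilde Y(x)=Y(y)+\big(D\gamma(x')\cdot Y'(y)\big)e_N,\qquad y=x-\gamma(x')e_N,$$
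where $Y'=(Y_1,\dots,Y_{N-1})$. This field is supported in $B_{7/8}$, it is tangent to $\partial\Omega$, and $\Vert\widetilde Y-Y\Vert_{C^2}\leq C_Y\theta$. Apply Lemma \ref{key} to $\widetilde Y$, and use $\Vert\varphi\Vert_{L^2}\leq C\Vert D\varphi\Vert_{L^2}$ to bound the error made by replacing $\widetilde Y$ with $Y$.
\end{proof}

It is convenient to allow complex $Y$ and $\varphi$, by setting
$$\A(Y)=\A(\re Y)+\A(\im Y),\qquad \B(Y,\varphi)=\B(\re Y,\re\varphi)+\B(\im Y,\im\varphi).$$
This amounts to conjugating one factor in each product and taking real parts. Clearly (\ref{master}) remains true. Below, $\tau\geq 1$ is a large parameter, $C$ depends only on $N$, $C_\tau$ depends only on $N$ and $\tau$, and $\mathcal R$ denotes any quantity such that
$$|\mathcal R|\leq C_\tau\Vert u\Vert_{L^2(U)}\Vert u\Vert_{H^1(U)}.$$

\begin{proposition}\label{H1int}
Let $2\leq N\leq 9$ and let $u$ be a stable solution of (\ref{system}) in $B_1$. Then $\Vert Du\Vert_{L^2(B_{1/2})}\leq C\Vert u\Vert_{L^1(B_1)}$.
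\end{proposition}

\begin{proof}
Replacing $u$ by $u(t\,\cdot)$ and letting $t\uparrow 1$, we may assume (I). Let $v=\zeta u$. Given $\omega\in S^{N-1}$, define $g:\R^N\to\R^m$ through its (unitary) Fourier transform,
$$\widehat g(k)=\frac{(\omega\cdot k)^2}{|k|^2}\,\widehat v(k).$$
Then $\Vert g\Vert_{L^2}\leq\Vert v\Vert_{L^2}$, $\Vert Dg\Vert_{L^2}\leq\Vert Dv\Vert_{L^2}$ and
$$
\int_{\R^N}\partial_\omega v\cdot\partial_\omega g=\int_{\R^N}|Dg|^2=\int_{\R^N}\frac{(\omega\cdot k)^4}{|k|^2}\,|\widehat v|^2\,dk=:X .
$$
Fix $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ in $B_{3/4}$, and take
$$
Y=\frac{1}{\ii\tau}\,\zeta\, e^{\ii\tau\omega\cdot x}\,\omega,\qquad \varphi=2\chi\, e^{\ii\tau\omega\cdot x}g .
$$
For a real function $\beta\in C_c^\infty(B_1)$, formula (\ref{comm}) gives $\A(\beta\omega)=Q(\beta\partial_\omega u)=\int|D\beta|^2|\partial_\omega u|^2$. Therefore
$$
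\A(Y)=\int_{B_1}\left(\zeta^2+\frac{|D\zeta|^2}{\tau^2}\right)|\partial_\omega u|^2\leq\int_{\R^N}|\partial_\omega v|^2+\frac{C}{\tau^2}E+\mathcal R .
$$
In $\B(Y,\varphi)$ and in $\int|D\varphi|^2$, all terms containing $g$ undifferentiated are of type $\mathcal R$. Since $\re(e^{-\ii\tau\omega\cdot x}S_{ij})=2\zeta\omega_i\omega_j$, we obtain
$$
\B(Y,\varphi)=4\int_{B_1}\zeta\,\partial_\omega u\cdot\partial_\omega g+\mathcal R=4X+\mathcal R,\qquad \int_{B_1}|D\varphi|^2\leq 4X+\mathcal R .
$$
Thus (\ref{master}) gives
$$
\int_{\R^N}\left(4\frac{(\omega\cdot k)^4}{|k|^2}-(\omega\cdot k)^2\right)|\widehat v|^2\,dk\leq\frac{C}{\tau^2}E+\mathcal R .
$$
The averages of $\omega_1^2$ and $\omega_1^4$ over $S^{N-1}$ are $1/N$ and $3/(N(N+2))$. Averaging in $\omega$, we find
\begin{equation}\label{tenminusN}
\frac{10-N}{N(N+2)}\int_{\R^N}|Dv|^2\leq\frac{C}{\tau^2}E+\mathcal R .
\end{equation}
Given $\varepsilon>0$, we choose $\tau$ large. We then estimate $\mathcal R$ by Young's inequality and the interpolation inequality $\Vert u\Vert_{L^2}\leq\delta\Vert Du\Vert_{L^2}+C_\delta\Vert u\Vert_{L^1}$ (the scalar one, applied to $|u|$). This yields
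\begin{equation}\label{eps}
\int_{B_{1/2}}|Du|^2\leq\varepsilon\int_{B_1}|Du|^2+C_\varepsilon\Vert u\Vert_{L^1(B_1)}^2 .
\end{equation}

We conclude with Simon's absorption argument \cite{Si}. Let
$$\Sigma=\sup\left\{r^{N+2}\int_{B_r(y)}|Du|^2:\ B_{2r}(y)\subset B_1\right\}<\infty .$$
If $B_{2r}(y)\subset B_1$, cover $B_r(y)$ by a dimensional number of balls $B_{r/4}(y_i)$ with $y_i\in B_r(y)$. Then $B_r(y_i)\subset B_1$, and (\ref{eps}), rescaled to the balls $B_{r/2}(y_i)$, gives $\Sigma\leq C\varepsilon\Sigma+CC_\varepsilon\Vert u\Vert^2_{L^1(B_1)}$. It suffices to take $\varepsilon=1/(2C)$.
\end{proof}

Near the boundary only tangent fields are allowed. We combine tangential waves with a dilation in the normal direction.

\begin{lemma}\label{H1bdry}
Let $2\leq N\leq 9$ and $\varepsilon>0$. There exist $\theta_\varepsilon>0$ and $C_\varepsilon$, depending only on $N$ and $\varepsilon$, such that in situation (II) with $\theta\leq\theta_\varepsilon$,
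$$\int_{U\cap B_{1/2}}|Du|^2\leq\varepsilon\int_U|Du|^2+C_\varepsilon\int_U|u|^2 .$$
\end{lemma}

\begin{proof}
Fix $l\in\{1,\dots,N-1\}$ (there is no summation over $l$), and take
$$
Z=e^{\ii\tau x_l}\left(\frac{e_l}{\ii\tau}+x_Ne_N\right),\qquad Y=\zeta Z,\qquad\varphi=\frac12\,\zeta\, e^{\ii\tau x_l}u .
$$
Then (\ref{master}) gives
\begin{equation}\label{Ml}
0\leq\int_UM^l_{jk}\,\partial_ju\cdot\partial_ku+C_\tau\theta E+\mathcal R,
\end{equation}
where $M^l$ is the symmetric part of $A-\zeta\re(e^{-\ii\tau x_l}S)+\frac14\zeta^2I$, and $A$, $S$ are the matrices associated with $Y$. The matrix $M^l$ is smooth, is supported in $B_{3/4}$, and depends neither on $u$ nor on $\gamma$.

Let us compute $M^l$ on $\{x_N=0\}$. Put $\Pi=e_l\otimes e_l+e_N\otimes e_N$. We have $\dv Z=2e^{\ii\tau x_l}$ everywhere. On $\{x_N=0\}$ we have $Z=(\ii\tau)^{-1}e^{\ii\tau x_l}e_l$ and $DZ=e^{\ii\tau x_l}\Pi$. Hence, for the field $Z$, the three terms of $A$ in (\ref{defA}) are equal on this hyperplane to
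$$2\Pi,\qquad -\tfrac12(4\Pi-2\Pi)=-\Pi,\qquad -2e_l\otimes e_l .$$
There we also have $Z=O(1/\tau)$, $DZ=O(1)$ and $D^2Z=O(\tau)$, so every term in which a derivative falls on $\zeta$ is $O(1/\tau)$. It follows that
$$
M^l=\zeta^2\left(-3e_l\otimes e_l-e_N\otimes e_N+\tfrac14I\right)+O(1/\tau)\quad\mbox{ on }\{x_N=0\}.
$$
Let $M$ be the average of $M^1,\dots,M^{N-1}$. Since $\frac{3}{N-1}-\frac14\geq\frac18$, by continuity there is $d=d(N,\tau)\in(0,1/4)$ such that
$$M\leq\left(-\frac{\zeta^2}{8}+\frac C\tau\right)I\quad\mbox{ for }|x_N|\leq d .$$
Suppose that $\theta\leq d/2$. Then $U\subset\{x_N>-d\}$, and $B_{d/2}(x)\subset U$ for every $x\in B_{3/4}$ with $x_N\geq d$. By Proposition \ref{H1int} and a covering,
$$\int_{B_{3/4}\cap\{x_N\geq d\}}|Du|^2\leq C_\tau\int_U|u|^2,$$
which is of type $\mathcal R$. Averaging (\ref{Ml}) over $l$, we arrive at
$$\frac18\int_U\zeta^2|Du|^2\leq\left(\frac C\tau+C_\tau\theta\right)E+\mathcal R .$$
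Choose first $\tau$ large and then $\theta_\varepsilon$ small, and apply Young's inequality to $\mathcal R$.
\end{proof}

\begin{proposition}\label{H1glob}
Under the hypotheses of Theorem \ref{main} ii), we have $\Vert Du\Vert_{L^2(\Omega)}\leq C(\Omega)\Vert u\Vert_{L^1(\Omega)}$.
\end{proposition}

\begin{proof}
Let $\varepsilon=9^{-N}/2$ and $r=r_0(\Omega,\theta_\varepsilon)$, and let $\{x_i\}$ be a maximal $r/4$-separated subset of $\partial\Omega$. The balls $B_{r/2}(x_i)$ cover $\{\dist(\cdot,\partial\Omega)<r/4\}$, and no point belongs to more than $9^N$ of the balls $B_r(x_i)$. Using Lemma \ref{H1bdry} in these balls and Proposition \ref{H1int} in the rest of $\Omega$, we get
$$\int_\Omega|Du|^2\leq\frac12\int_\Omega|Du|^2+C(\Omega)\int_\Omega|u|^2 .$$
The claim follows from the interpolation inequality used above.
\end{proof}

\section{The case $N\leq 9$}\label{small}

The H\"older estimates will follow from the decay of the scale invariant energy.

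\begin{lemma}\label{decay}
Let $3\leq N\leq 9$. There exist $\rho\in(0,1/2)$ and $\theta_0>0$, depending only on $N$, with the following property. In situation (I), and in situation (II) with $\theta\leq\theta_0$, there is $r\in[\rho,1/2]$ such that
$$r^{2-N}\int_{U\cap B_r}|Du|^2\leq\frac12\int_U|Du|^2 .$$
\end{lemma}

\begin{proof}
The number $\rho\in(0,1/2)$ will be chosen at the end, and the constants $C$, $C_1$, $C_2$ do not depend on it. In case (II) we extend $u$ by zero to $B_1$. Put
$$a=N-2,\qquad r=|x|,\qquad s=\rho^2+r^2,\qquad\eta=\zeta s^{-a/4},\qquad w=x\cdot Du=ru_r,$$
and
$$
H=\int_{B_{1/2}}\eta^2|Du|^2,\qquad J=\int_{B_{1/2}}\frac{\eta^2}{s}\left(\rho^2|Du|^2+|w|^2\right).
$$
Observe that $\int_{B_{1/2}}\eta^2|u_r|^2\leq J$.

In case (I) let $v=u-\overline u(r)$, where $\overline u(r)$ is the mean of $u$ over $\partial B_r$. In case (II) let $v=u$, which vanishes on $\partial B_r\cap\{x_N\leq-r/2\}$. In both cases the Poincar\'e inequality on spheres applies to $v$, and for a.e. $r\in(0,1)$ we have
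\begin{equation}\label{spheres}
\begin{split}
\int_{\partial B_r}\left(\frac{|v|^2}{r^2}+|Dv|^2\right)&\leq C\int_{\partial B_r}|Du|^2,\\
\int_{\partial B_r}\partial_iu\cdot\partial_iv&\geq\int_{\partial B_r}\left(|Du|^2-|u_r|^2\right).
\end{split}
\end{equation}
We will apply (\ref{master}) to $Y=\eta x$ and $\varphi=t\eta v$, with $t>0$ small.

Write $D\eta=\psi x$, so that $\psi=-a\eta/(2s)$ in $B_{1/2}$. From (\ref{defA}),
\begin{gather*}
S=2(\eta I+\psi\,x\otimes x),\qquad D\dv Y=\big((N+2)\psi+r\psi_r\big)x,\\
A=-(a\eta^2+2\eta\psi r^2)I+(4\eta\psi+\psi^2r^2)\,x\otimes x .
\end{gather*}
As in \cite{CFRS}, this gives in $B_{1/2}$
$$
A_{jk}\,\partial_ju\cdot\partial_ku=-\frac{\eta^2}{s}\left(a\rho^2|Du|^2+\Big(2a-\frac{a^2r^2}{4s}\Big)|w|^2\right).
$$
Since $1\leq a\leq 7$, we have $2a-a^2/4\geq 1$. Outside $B_{1/2}$, the function $\eta$ and its derivatives are bounded independently of $\rho$. Hence
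\begin{equation}\label{d1}
\A(Y)\leq-J+CE .
\end{equation}

Next, $|\psi|+r|\psi_r|\leq C\eta/s$ in $B_{1/2}$. So in this ball the integrand of $\B(Y,\eta v)$ is at least
$$2\eta^2\,\partial_iu\cdot\partial_iv-C\,\frac{\eta^2}{s}\,|w|\left(|v|+r|Dv|\right).$$
By (\ref{spheres}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{d2}
\B(Y,\eta v)\geq 2H-2J-C\sqrt{HJ}-CE\geq H-CJ-CE .
\end{equation}
Again by (\ref{spheres}),
\begin{equation}\label{d3}
\int_U|D(\eta v)|^2\leq C(H+E).
\end{equation}

Let $C_1\geq1$ be larger than the final constants in (\ref{d1})--(\ref{d3}), and let $t=1/(2C_1)$. Since $H\leq\rho^{-a}E$, inequality (\ref{master}) gives
$$2t\,(H-C_1J-C_1E)\leq-J+C_1E+\frac t2(H+E)+C_\rho\theta E,$$
where $C_\rho$ depends only on $N$ and $\rho$. The terms in $J$ cancel. We conclude that $H\leq CE$, provided that $C_\rho\theta\leq1$. By Fubini's theorem,
\begin{align*}
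\int_\rho^{1/2}\left(r^{-a}\int_{B_r}|Du|^2\right)\frac{dr}{r}&\leq\frac1a\int_{B_{1/2}}\max\{\rho,|x|\}^{-a}|Du|^2\\
&\leq 2^{a/2}H\leq C_2E .
\end{align*}
The lemma follows by fixing $\rho$ with $\log(1/(2\rho))>2C_2$, and then $\theta_0\leq 1/C_\rho$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Let $\mathcal D(x,r)=r^{2-N}\int_{\Omega\cap B_r(x)}|Du|^2$, where $\Omega=B_1$ in case i). We claim that
\begin{equation}\label{morrey}
\mathcal D(x,r)\leq C\left(\frac rR\right)^{2\alpha}\mathcal D(x,R),\qquad 0<r\leq R,
\end{equation}
whenever $B_R(x)\subset\Omega$ and, in case ii), also whenever $x\in\partial\Omega$ and $R\leq r_0=r_0(\Omega,\theta_0)$.

Suppose first that $N\geq3$, and define $\alpha$ by $\rho^{2\alpha}=1/2$. In the interior case we may assume that $\overline B_R(x)\subset\Omega$. Iterating Lemma \ref{decay}, we find radii $R_0=R$ and $R_{k+1}\in[\rho R_k,R_k/2]$ with $\mathcal D(x,R_k)\leq2^{-k}\mathcal D(x,R)$. If $R_{k+1}<r\leq R_k$, then $r\geq\rho^{k+1}R$ and
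$$\mathcal D(x,r)\leq\rho^{2-N}2^{-k}\,\mathcal D(x,R)\leq2\rho^{2-N}(r/R)^{2\alpha}\,\mathcal D(x,R).$$
If $N=2$, we regard $u$ as a solution in $\Omega\times\R$. It is stable there, as one sees by integrating the stability inequality over the slices. Its scale invariant energy at radius $r$ lies between constant multiples of $\mathcal D(x,r/2)$ and $\mathcal D(x,r)$, so (\ref{morrey}) follows from the case $N=3$.

In case i), Proposition \ref{H1int} and (\ref{morrey}) give $\mathcal D(x,r)\leq Cr^{2\alpha}\Vert u\Vert_{L^1(B_1)}^2$ for $x\in B_{3/4}$ and $r\leq1/8$. We apply Morrey's lemma \cite[Theorem 7.19]{GT} to $e\cdot u$, for each unit vector $e\in\R^m$. This bounds the $C^\alpha$ seminorm of $u$ in $\overline B_{1/2}$, and hence the full norm, by $C\Vert u\Vert_{L^1(B_1)}$.

In case ii), we extend $u$ by zero and check that
$$\mathcal D(x,r)\leq C(\Omega)\,r^{2\alpha}\int_\Omega|Du|^2\, ,\qquad\forall x\in\R^N,\ 0<r\leq r_0/2 .$$
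If $B_r(x)$ meets $\partial\Omega$ at a point $x_0$, use $B_r(x)\subset B_{2r}(x_0)$ and (\ref{morrey}) at $x_0$. If $B_r(x)\subset\Omega$, use (\ref{morrey}) with $R=\min\{\dist(x,\partial\Omega),r_0/2\}$. When $R<r_0/2$, use in addition that $B_R(x)\subset B_{2R}(x_0)$ for some $x_0\in\partial\Omega$. Now Morrey's lemma and Proposition \ref{H1glob} complete the proof. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{extremal}.} i) We first show that the stable solutions with $\lambda\geq\lambda_0$ are bounded in $L^1$. Otherwise there are stable solutions $u_j$ of $(P_{\lambda_j})$ with $\lambda_j\geq\lambda_0$ and $M_j=\Vert u_j\Vert_{L^1}\to\infty$. By Theorem \ref{main}, a subsequence of $v_j=u_j/M_j$ converges, uniformly and weakly in $H_0^1$, to some $v$ with $\Vert v\Vert_{L^1}=1$. By convexity,
$$
\int_\Omega\big(F(u_j)-F(0)\big)\leq\int_\Omega\nabla F(u_j)\cdot u_j=\frac1{\lambda_j}\int_\Omega|Du_j|^2\leq\frac{C}{\lambda_0}M_j^2 .
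$$
The functions $F(u_j)/M_j^2$ are uniformly bounded from below, because $F$ lies above an affine function. By (\ref{super}) they tend to $+\infty$ wherever $v\notin K$. Fatou's lemma shows that $v\in K$ a.e. But then
$$
\int_\Omega|Dv|^2=\lim_{j\to\infty}\int_\Omega\partial_iv_j\cdot\partial_iv=\lim_{j\to\infty}\frac{\lambda_j}{M_j}\int_\Omega\nabla F(u_j)\cdot v\leq0,
$$
so $v=0$, a contradiction. By Theorem \ref{main}, these solutions are therefore bounded in $H_0^1\cap C^\alpha(\overline\Omega)$.

Suppose now that there are stable solutions $u_j$ with $\lambda_j\to\infty$. A subsequence converges uniformly to some $u\in C(\overline\Omega;\R^m)$ vanishing on $\partial\Omega$, and $\nabla F(u_j)=-\Delta u_j/\lambda_j\to0$ in $H^{-1}$. Thus $\nabla F(u)\equiv0$, which contradicts $\nabla F(0)\neq0$. Hence $\lambda$ is bounded too. Compactness follows from the $W^{2,p}$ and Schauder estimates \cite{GT}, since stability passes to the limit.

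ii) The map $(\lambda,u)\mapsto u-\lambda(-\Delta)^{-1}\nabla F(u)$ is of class $C^1$ on the space of continuous functions vanishing on $\partial\Omega$, and its zeros are classical solutions. At a strictly stable solution, its derivative in $u$ is invertible by the Fredholm alternative. The implicit function theorem gives a unique maximal branch, with $\lambda^\ast>0$. By i), $\lambda^\ast<\infty$, the branch is relatively compact, and each limit point $u^\ast$ is a stable solution of $(P_{\lambda^\ast})$.

If $u^\ast$ were strictly stable, the solutions near $(\lambda^\ast,u^\ast)$ would form a curve of strictly stable solutions parametrized by $\lambda$. This curve would contain points of the branch. By local uniqueness it would then continue the branch beyond $\lambda^\ast$, which is impossible. \qed

\medskip

We point out two consequences. The first one covers the Toda systems, for which $(c_{ij})$ is a symmetric Cartan matrix.

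\begin{corollary}
Let $2\leq N\leq9$ and let $(c_{ij})$ be any symmetric positive definite $m\times m$ matrix. Choose a basis $b_1,\dots,b_m$ of $\R^m$ with $b_i\cdot b_j=c_{ij}$. Then the conclusions of Theorem \ref{extremal} hold for the system
$$-\Delta v_i=\lambda\sum_{j=1}^mc_{ij}e^{v_j}\ \mbox{ in }\Omega,\qquad v_i=0\ \mbox{ on }\partial\Omega,$$
written in the form $(P_\lambda)$ by means of $v_i=b_i\cdot u$.
\end{corollary}

\begin{proof}
Here $F(z)=\sum_je^{b_j\cdot z}$ is convex and $\nabla F(0)=\sum_jb_j\neq0$. Take $K=\{z:\,b_j\cdot z\leq0\mbox{ for all }j\}$. Then $\dist(z,K)\leq C\max_j(b_j\cdot z)^+$, and (\ref{super}) follows.
\end{proof}

\begin{corollary}
Let $2\leq N\leq9$ and let $F$ satisfy (\ref{convex}). Every stable solution of (\ref{system}) in $\R^N$ with $|u(x)|=o(|x|^\alpha)$ at infinity is constant.
\end{corollary}

\begin{proof}
By Theorem \ref{main} i), rescaled, the $C^\alpha$ seminorm of $u$ in $B_{R/2}$ is at most $CR^{-N-\alpha}\Vert u\Vert_{L^1(B_R)}$. This tends to zero as $R\to\infty$.
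\end{proof}

\section{The case $N\geq 10$}\label{large}

The solutions in Theorem \ref{ten} are built from plane waves in many directions, with one pair of components for each direction. Their stability rests on the following lemma, which is the counterpart of (\ref{tenminusN}).

Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\R^{10}$, and fix $R>0$. For a probability measure $\sigma$ on $S^9$, define an operator on $L^2(B_R;\R^{10})$ by
$$
T_\sigma b(x)=\int_{B_R}\Gamma(x-y)\left(\int_{S^9}\cos\big(\omega\cdot(x-y)\big)\,\omega\otimes\omega\,d\sigma(\omega)\right)b(y)\,dy .
$$

\begin{lemma}\label{norm}
If $\sigma_0$ is the uniform probability measure on $S^9$, then $\Vert T_{\sigma_0}\Vert<1/10$.
\end{lemma}

\begin{proof}
Extending $b$ by zero and using Plancherel's theorem, we have
$$
10\,\langle T_{\sigma_0}b,b\rangle=\int_{\R^{10}}\mu(k)\,\widehat b(k)\cdot\overline{\widehat b(k)}\,dk,\qquad\mu(k)=10\int_{S^9}\frac{\omega\otimes\omega}{|k-\omega|^2}\,d\sigma_0(\omega).
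$$
The operator $T_{\sigma_0}$ is self-adjoint, nonnegative and compact, so its norm is an eigenvalue. It is therefore enough to prove that $\mu(k)<I$ for a.e. $k$.

Let $r=|k|$. By symmetry, $\mu(k)$ has an eigenvalue $\mu_1(r)$ in the direction of $k$ and an eigenvalue $\mu_2(r)$ on $k^\perp$. They are given by
$$
\mu_1(r)=c_1\int_0^\pi\frac{\cos^2t\,\sin^8t\,dt}{1-2r\cos t+r^2},\qquad\mu_2(r)=c_2\int_0^\pi\frac{\sin^{10}t\,dt}{1-2r\cos t+r^2},
$$
where the constants are determined by $\mu_1(0)=\mu_2(0)=1$. For $r<1$ we use the expansions
\begin{align*}
\frac{\sin t}{1-2r\cos t+r^2}&=\sum_{n\geq0}r^n\sin(n+1)t,\\
256\cos^2t\,\sin^7t&=14\sin t-8\sin5t+5\sin7t-\sin9t,\\
256\sin^9t&=126\sin t-84\sin3t+36\sin5t-9\sin7t+\sin9t .
\end{align*}
By orthogonality,
$$
\mu_1(r)=1-\frac{r^4(8-5r^2+r^4)}{14},\qquad\mu_2(r)=1-\frac{r^2(84-36r^2+9r^4-r^6)}{126}.
$$
Both are less than $1$ for $0<r<1$. For $r>1$ we have $\mu_i(r)=r^{-2}\mu_i(1/r)<1$.
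\end{proof}

\noindent{\bf Proof of Theorem \ref{ten}.} Adding dummy variables preserves stability, so we may take $N=10$. By scaling, it suffices to find a stable solution in $B_R$ with $|u|\equiv|Du|\equiv1$.

Points with rational coordinates are dense in $S^9$. Hence $\sigma_0$ is a weak limit of probability measures $\sigma=\sum_{n=1}^Lp_n\delta_{\omega_n}$ with $p_n>0$ and $\omega_n$ rational. Along such a sequence, the inner integral in the definition of $T_\sigma$ converges uniformly for $x,y\in B_R$, so $T_\sigma\to T_{\sigma_0}$ in norm. Moreover, the least eigenvalue $\nu$ of the matrix $G=\int\omega\otimes\omega\,d\sigma$ tends to $1/10$. By Lemma \ref{norm} we can fix $\sigma$ with $\nu>0$ and
$$\kappa:=\Vert T_\sigma\Vert/\nu<1 .$$
Let $m=2L$ and
$$u(x)=\big(\sqrt{p_n}\cos(\omega_n\cdot x),\ \sqrt{p_n}\sin(\omega_n\cdot x)\big)_{n=1,\dots,L}.$$
Then $-\Delta u=u$, $|u|\equiv|Du|\equiv1$ and
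\begin{equation}\label{gram}
\partial_iu(x)\cdot\partial_ju(y)=\int_{S^9}\omega_i\omega_j\cos\big(\omega\cdot(x-y)\big)\,d\sigma(\omega).
\end{equation}
In particular $\partial_iu\cdot\partial_ju=G_{ij}$, and $u$ is an immersion. It is also a periodic group homomorphism into a product of circles. Its image $\mathcal M$ is therefore a compact embedded torus of dimension $10$ in the unit sphere of $\R^m$. Let $P(x)$ be the orthogonal projection of $\R^m$ onto the tangent space of $\mathcal M$ at $u(x)$.

Given $\xi\in C_c^\infty(B_R;\R^m)$, put $b_j=\xi\cdot\partial_ju$ and $g=b_j\partial_ju$. By (\ref{gram}), $\int g\cdot(\Gamma\ast g)=\langle T_\sigma b,b\rangle$. Hence
$$
\int|b|^2=\int\xi\cdot g\leq\Vert D\xi\Vert_{L^2}\langle T_\sigma b,b\rangle^{1/2}\leq\Vert T_\sigma\Vert^{1/2}\Vert D\xi\Vert_{L^2}\Vert b\Vert_{L^2}.
$$
Since $|P\xi|^2=G^{-1}b\cdot b\leq|b|^2/\nu$, we get $\int|P\xi|^2\leq\kappa\int|D\xi|^2$. By the Poincar\'e inequality, there is $\varepsilon\in(0,1)$ such that
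\begin{equation}\label{stab10}
\int_{B_R}\left(|P\xi|^2+\varepsilon|\xi|^2\right)\leq\int_{B_R}|D\xi|^2\, ,\qquad\forall\xi\in C_c^\infty(B_R;\R^m).
\end{equation}

It remains to construct $F$. The function
$$F_0(z)=\max_{y\in\mathcal M}\,y\cdot z=\tfrac12\left(|z|^2+1-\dist(z,\mathcal M)^2\right)$$
is convex. In a tubular neighborhood $W$ of $\mathcal M$ it is smooth, and its gradient is the nearest point projection onto $\mathcal M$. Thus $F_1=(1-\varepsilon)F_0+\frac\varepsilon2|z|^2$ satisfies
$$\nabla F_1(u)=u,\qquad\nabla^2F_1(u)=(1-\varepsilon)P+\varepsilon I .$$
Take $\chi\in C_c^\infty(W)$ with $\chi=1$ near $\mathcal M$. Let $F_1^\delta$ be the mollification of $F_1$ at scale $\delta$, and set $F=F_1^\delta+\chi(F_1-F_1^\delta)$. We have $\nabla^2F_1^\delta\geq\varepsilon I$, and $\chi(F_1-F_1^\delta)\to0$ in $C^2$ as $\delta\to0$. So $F$ is smooth and convex for small $\delta$, and it coincides with $F_1$ near $\mathcal M$. Consequently $u$ solves (\ref{system}), and it is stable in $B_R$ by (\ref{stab10}). \qed

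\section{The case of nonconvex potentials}\label{last}

For $m=1$ and $N\leq9$, stable solutions are locally bounded in terms of their $H^1$ norm, whatever the nonlinearity \cite{HZZ}. This is false for systems.

\begin{proposition}\label{nonconvex}
Let $N\geq2$. There exist $F_j\in C^\infty(\R^3)$ and stable solutions $u_j$ of $-\Delta u_j=\nabla F_j(u_j)$ in $B_1$ which are bounded in $H^1(B_1)$ and satisfy $|u_j(0)|\to\infty$.
\end{proposition}

\begin{proof}
It suffices to treat $N=2$. We use the lower bound of Bethuel, Brezis and H\'elein \cite[Chapter V]{BBH}: there is a constant $C$ such that
\begin{equation}\label{GL}
\int_{B_1}\left(\frac{|Dv|^2}{2}+\frac{(1-|v|^2)^2}{4\varepsilon^2}\right)\geq\pi\log\frac1\varepsilon-C
\end{equation}
for all $\varepsilon>0$ and all $v\in H^1(B_1;\R^2)$ with $v(x)=x$ on $\partial B_1$.

For small $\varepsilon$, let $u=(v,h):B_1\to\R^2\times\R$ minimize
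$$
\mathcal E(v,h)=\int_{B_1}\left(\frac{|Dv|^2+|Dh|^2}{2}+e^{-h}\,\frac{(1-|v|^2)^2}{4\varepsilon^2}\right)
$$
with $v=x$ and $h=0$ on $\partial B_1$. A minimizer exists by the direct method, and by truncation we may take $|v|\leq1$ and $h\geq0$. The Euler--Lagrange system then has a bounded right-hand side. So $u$ is a smooth stable solution of (\ref{system}), with $F(v,h)=-e^{-h}(1-|v|^2)^2/(4\varepsilon^2)$.

Put $\ell=\log(1/\varepsilon)$ and $\varrho(x)=\max\{|x|,\varepsilon^{7/8}\}$. Comparing $u$ with the map $(x/\varrho,-\frac27\log\varrho)$, we find
$$\mathcal E(u)\leq\pi\left(1+\frac4{49}\right)\frac{7\ell}{8}+C=\frac{53}{56}\,\pi\ell+C .$$
On the other hand, let $h$ attain its maximum at $x_0$. By (\ref{GL}), with $\varepsilon e^{h(x_0)/2}$ in place of $\varepsilon$, we have $\mathcal E(u)\geq\pi\ell-\frac\pi2h(x_0)-C$. Therefore
$$h(x_0)\geq\frac{3}{28}\,\ell-C,\qquad\int_{B_1}|Du|^2\leq C\ell .$$

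Let $d=1-|x_0|>0$. The extension of $h$ by zero vanishes on a fixed proportion of $B_{2d}(x_0)$, so the Poincar\'e inequality gives $d^{-2}\int_{B_d(x_0)}h^2\leq C\ell$. Hence the maps $\ell^{-1/2}u(x_0+dx)$ are bounded in $H^1(B_1)$. They are stable solutions for the potentials $z\mapsto d^2\ell^{-1}F(\ell^{1/2}z)$, and their modulus at the origin tends to infinity as $\varepsilon\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, Boston, 1994.

\bibitem{Bre} H. Brezis, Is there failure of the inverse function theorem?, in: \emph{Morse Theory, Minimax Theory and Their Applications to Nonlinear Differential Equations}, Int. Press, Somerville, 2003, 23--33.

\bibitem{BV} H. Brezis, J. L. V\'azquez, Blow-up solutions of some nonlinear elliptic problems, Rev. Mat. Univ. Complut. Madrid 10 (1997), 443--469.

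\bibitem{Cq} X. Cabr\'e, H\"older regularity of stable solutions to semilinear elliptic equations up to $\R^9$: full quantitative proofs, arXiv:2205.11352.

\bibitem{Csurvey} X. Cabr\'e, Stable solutions to reaction-diffusion elliptic problems, arXiv:2603.03161.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, Acta Math. 224 (2020), 187--252.

\bibitem{CF} C. Cowan, M. Fazly, Regularity of the extremal solutions associated to some elliptic systems, J. Differential Equations 257 (2014), 4087--4107.

\bibitem{Dup} L. Dupaigne, \emph{Stable Solutions of Elliptic Partial Differential Equations}, Chapman \& Hall/CRC, Boca Raton, 2011.

\bibitem{Fa} M. Fazly, Rigidity results for stable solutions of symmetric systems, arXiv:1410.1831.

\bibitem{FS} M. Fazly, H. Shahgholian, Monotonicity formulas for coupled elliptic gradient systems with applications, arXiv:1509.08153.

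\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

\bibitem{HZZ} L.-H. Huang, Y. Zhou, W. Zou, Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities, arXiv:2610.21641.

\bibitem{JL} D. D. Joseph, T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, Arch. Rational Mech. Anal. 49 (1973), 241--269.

\bibitem{Le} P. Le, Boundary regularity without convexity and finite Morse index bounds, arXiv:2612.47311.

\bibitem{Si} L. Simon, \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, Basel, 1996.

\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Rational Mech. Anal. 141 (1998), 375--400.

\bibitem{Wa} K. Wang, Stable and finite Morse index solutions of Toda system, J. Differential Equations 268 (2019), 60--79.

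\end{thebibliography}

\end{document}
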